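# Generation by 1/f and finite length over modular invariant rings and rings of finite F-representation type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Àlvarez Montaner and Lyubeznik proved that, for a polynomial ring $R$ of characteristic $p$, the $D$-module $R_f$ is generated by $1/f$. We prove this, together with finite length of $R_f$, for the invariant ring of every finite linear group, including the modular case. We prove the same for every ring that locally has finite F-representation type, with no grading or F-purity hypothesis. Our method also shows that invariant rings of finite linear groups over $\overline{\mathbb F}_p$ have finite F-representation type, which answers a question of Hashimoto and Singh. Generation fails for some strongly F-regular hypersurfaces and for some non-linear actions of $\mathbb Z/p$.

## 1. Introduction

Commutative rings are Noetherian of characteristic $p>0$, and $q=p^e$. An F-finite ring $R$ has *finite F-representation type* (FFRT) if all the modules $F^e_*R$ are direct sums of copies of finitely many finitely generated modules. This notion is due to Smith and Van den Bergh [SV].

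### Known results

The theorem of [AL] states that $R_f=D_{R|k}\cdot f^{-1}$ for $R=k[x_1,\dots,x_n]$ and any field $k$. It has been extended as follows.

* Àlvarez Montaner, Blickle and Lyubeznik [ABL] proved it for power series rings, and for regular rings of finite type over an F-finite regular local ring.
* Takagi and Takahashi [TT] proved it for positively graded rings with graded FFRT. They asked whether the underlying stabilization statement holds without a grading [TT, §2].
* It passes to direct summands by the method of [AHN]. The Bernstein–Sato theory of [JNQ] likewise applies to graded FFRT rings and to direct summands of regular rings.

Finite length of $R_f$ is known for the regular rings above [Bo, Ly], with degree bounds for polynomial rings [KMSZ]. It is also known for their direct summands [AHN] and for strongly F-regular graded FFRT rings [A+]. For rings whose completed local rings have FFRT, Quinlan-Gallego [QG] constructed a category of unit modules satisfying the ascending chain condition. He deduced that local cohomology modules have finitely many associated primes.

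Modular invariant rings lie outside these classes in general. Hashimoto and Singh [HS] found a finite linear group whose invariant ring neither has FFRT nor is F-pure. They proved FFRT for monomial representations and left open whether it always holds over $\overline{\mathbb F}_p$.

### New results

**Theorem A.** *Let $k$ be any field of characteristic $p$, let $G\subset GL_n(k)$ be any finite group, and let $R=k[x_1,\dots,x_n]^G$. There is a constant $C$ such that, for every nonzero $f\in R$:*

1. *$R_f$ is generated by $1/f$ as a $D_{R|k}$-module;*
2. *$R_f$ has length at most $C(1+\deg f)^n$ as a $D_{R|k}$-module.*

*Consequently every local cohomology module $H^i_I(R)$ has finite length over $D_{R|k}$ and has finitely many associated primes.*

The case $G=1$ of part (1) is the theorem of [AL].

**Theorem B.** *Let $R$ be an F-finite ring whose completions at maximal ideals have FFRT. For every $f\in R$, the $D_R$-module $R_f$ is generated by $1/f$ and has finite length. Every $H^i_I(R)$ has finite length over $D_R$.*

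Here $R$ need not be graded, reduced or F-pure. The proof answers the question of Takagi and Takahashi affirmatively.

**Theorem C.** *Let $k$ be perfect, and let $G\subset GL_n(k)$ be a finite group whose matrix entries are algebraic over $\mathbb F_p$. Then $k[x_1,\dots,x_n]^G$ has FFRT.*

**Theorem D.** *Over every algebraically closed field of characteristic $p$, there are rings $R$ of each of the following kinds for which some $R_f$ is not finitely generated over $D_R$:*

1. *a strongly F-regular graded hypersurface;*
2. *the invariant ring of a non-linear action of $\mathbb Z/p$ on a polynomial ring.*

The main new tool is Theorem 4.1, a uniform length bound for truncated polynomial rings. It is in the spirit of the finiteness theorem of Karagueuzian and Symonds [KS], which we do not use.

## 2. Preliminaries

Write $R^{(q)}$ for the subring of $q$-th powers. For F-finite $R$, put
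$$D_R^{(e)}=\operatorname{End}_{R^{(q)}}(R),\qquad D_R=\bigcup_e D^{(e)}_R.$$
Then $D_R=D_{R|k}$ for every perfect subfield $k$. An operator $\delta\in D_R^{(e)}$ acts on $R_f$ by $\delta(r/f^{mq})=\delta(r)/f^{mq}$.

**Direct summands** (compare [AHN]). Let $R\subset R'$ be F-finite rings with an $R$-linear retraction $\rho$. If $\delta\in D_{R'}$, then $\rho\delta|_R\in D_R$. Hence $\rho(D_{R'}\mathcal N)=\mathcal N$ for every $D_R$-submodule $\mathcal N\subset R_f$. So generation by $1/f$, and upper bounds on length, pass from $R'_f$ to $R_f$.

**Field extension.** If $R$ is of finite type over $k$, then $D_{R\otimes\bar k|\bar k}=D_{R|k}\otimes\bar k$. Both properties therefore descend from $R\otimes\bar k$ to $R$.

Taking invariants commutes with field extension. If $G$ acts on a polynomial ring $S$ and $G_p$ is a Sylow $p$-subgroup, then $[G:G_p]^{-1}\operatorname{Tr}_{G_p}^G$ retracts $S^{G_p}$ onto $S^G$. Here $\operatorname{Tr}_K^G(s)=\sum_{gK\in G/K}gs$ is the transfer. Thus **it suffices to prove Theorem A for $p$-groups over algebraically closed fields.**

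**Local cohomology.** By the Čech complex, $H^i_I(R)$ is a $D$-subquotient of a finite sum of modules $R_f$. A simple $D$-module $\mathcal N$ has exactly one associated prime, because each $H^0_{\mathfrak p}(\mathcal N)$ is a $D$-submodule. So the assertions on local cohomology in Theorems A and B follow from finite length of all $R_f$.

**Hasse derivatives.** In Sections 3 and 4, $k$ is algebraically closed and $G$ is a $p$-group. It acts linearly, not necessarily faithfully, on an $n$-dimensional space $V$. Let $S=k[V]$, with homogeneous maximal ideal $\mathfrak m$. For $u\in V$, define $\partial_u^{[j]}$ by
$$s(v+tu)=\sum_j(\partial_u^{[j]}s)(v)\,t^j .$$

These operators commute with each other, satisfy the Leibniz rule, and commute with restriction to any subspace containing $u$. They are nilpotent for $j>0$ and $S^{(q)}$-linear for $j<q$. Also $g\,\partial_u^{[j]}g^{-1}=\partial_{gu}^{[j]}$.

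For a subspace $U\subset V$, let $\Gamma_q(U)$ be the algebra generated by the $\partial_u^{[j]}$ with $u\in U$ and $j<q$. For any basis $u_i$ of $U$, it is spanned by the products $\partial^{[\alpha]}=\prod_i\partial_{u_i}^{[\alpha_i]}$ with all $\alpha_i<q$.

## 3. Generation over invariant rings

We need two known facts and include their proofs. For the first, compare [Fl]. The second goes back to work of Hironaka and Giraud on additive polynomials.

**Lemma 3.1.** *Let $I=\sum_{K\subsetneq G}\operatorname{Tr}_K^G(S^K)$, and let $\mathfrak p$ be the kernel of the restriction $S^G\to k[V^G]$. Then $\mathfrak p\subset\sqrt I$. In particular, $\dim S^G/I\le\dim V^G$.*

*Proof.* Let $v\notin V^G$ have stabilizer $K$. Choose $s\in S$ equal to $1$ at $v$ and to $0$ on the rest of the orbit $Gv$. The $K$-invariant $s'=\prod_{h\in K}hs$ has the same values on this orbit. Thus $\operatorname{Tr}_K^G(s')(v)=1$. Now apply the Nullstellensatz. ∎

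**Lemma 3.2.** *Let $B\subset k[U]$ be a graded subalgebra that is stable under all Hasse derivatives and contains $k[U]^{(q)}$ for some $q$. Then $B=k[y_1^{q_1},\dots,y_d^{q_d}]$ for suitable linear coordinates $y_i$ on $U$ and powers $q_i$ of $p$.*

*Proof.* The spaces $Y_j=\{y\in U^*:y^{p^j}\in B\}$ increase to $U^*$. Choose a basis $y_i$ adapted to this flag. Let $q_i$ be the least power of $p$ with $y_i^{q_i}\in B$, and put $B'=k[y_1^{q_1},\dots,y_d^{q_d}]$.

Suppose that $b\in B\setminus B'$ is homogeneous of least degree. We may assume that no monomial of $b$ lies in $B'$. Given a monomial $y^\beta$ of $b$, choose $i$ with $q_i\nmid\beta_i$. Let $p^j<q_i$ be the exact power of $p$ dividing $\beta_i$, and define $\alpha$ by $y^\alpha=y^\beta/y_i^{p^j}$.

Since $\binom{\beta_i}{p^j}\ne0$ in $k$, the monomial $y_i^{p^j}$ occurs in $\partial^{[\alpha]}b$. Hence $\partial^{[\alpha]}b\in B\setminus B'$, and minimality forces $\alpha=0$. This holds for every monomial of $b$. So $b=y^{p^j}$ for a nonzero combination $y$ of basis vectors outside $Y_j$. This contradicts the definition of $Y_j$. ∎

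**Proof of Theorem A(1).** We use induction on $|G|$. Put $R=S^G$ and $\mathcal N=D_R\cdot f^{-1}$, and let $I$ and $\mathfrak p$ be as in Lemma 3.1.

Let $K\subsetneq G$ and $w\in(S^K)_f$. By induction, $w=\delta(1/f)$ for some $\delta\in D_{S^K}$. Since $\operatorname{Tr}_K^G\circ\,\delta|_R\in D_R$, we get $\operatorname{Tr}_K^G(w)\in\mathcal N$. Thus
$$IR_f\subset\mathcal N .$$

Put $U=V^G$. Hasse derivatives along $U$ commute with $G$, so they restrict to elements of $D_R$, and they preserve $\mathfrak p$. The ring $B=R/\mathfrak p\subset k[U]$ is therefore stable under all Hasse derivatives. It contains $k[U]^{(|G|)}$, since $\prod_g gs$ restricts to $(s|_U)^{|G|}$.

By Lemma 3.2, $B$ is a polynomial ring in variables $y_i^{q_i}$. Its own Hasse derivatives are induced by the operators $\partial_{u_i}^{[jq_i]}$, where $u_i$ is the basis dual to $y_i$. So every element of $D_B$ is induced by an element of $D_R$ that preserves $\mathfrak p$.

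By [AL], applied to $B$, the module $\mathcal N$ surjects onto $B_f$. (This is trivial if $f\in\mathfrak p$.) Hence $R_f=\mathcal N+\mathfrak pR_f$. Iterating gives $R_f=\mathcal N+\mathfrak p^mR_f$ for all $m$. For large $m$ we have $\mathfrak p^m\subset I$, so $R_f=\mathcal N$. ∎

## 4. A uniform length bound

Let $\mathcal E_q=\operatorname{End}_{S^{(q)}}(S)^G$. This algebra acts on $S/\mathfrak m^{[q]}$, a space of dimension $q^n$.

**Theorem 4.1.** *The length of $S/\mathfrak m^{[q]}$ over $\mathcal E_q$ is bounded independently of $q$.*

We may assume $q\ge|G|$. In this section, "bounded" and $O(\cdot)$ refer to varying $q$. We attach a module $L_H$ to each subgroup $H$, with $L_1=S/\mathfrak m^{[q]}$, and bound the lengths of all of them by descending induction.

### 4.1. Operators attached to subgroups

For $H\le G$, define the subalgebra
$$A_H=\{s\in S^H:\ s|_{V^K}\in k[V^K]^{(|K|)}\text{ for every }K\le H\}.$$
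It is stable under $\Gamma_q(V^H)$ and contains every norm $\prod_{h\in H}hs$. Restriction therefore maps it onto
$$k[V^H]^{(|H|)}=k[z_1,\dots,z_d],\qquad z_i=y_i^{|H|},$$
where $y_1,\dots,y_d$ are linear coordinates on $V^H$. Put
$$L_H=k[z_1,\dots,z_d]/(z_1^{q/|H|},\dots,z_d^{q/|H|}),\qquad J_H=\ker(A_H\to L_H).$$

Let $\mathcal O_H\subset\operatorname{End}_{S^{(q)}}(S)$ be the algebra generated by $A_H$ and $\Gamma_q(V^H)$. It commutes with $H$ and preserves $A_H$ and $J_H$, so it acts on $L_H$. The group $N_G(H)/H$ also acts on $L_H$, linearly in the $z_i$. We have
$$g\mathcal O_Hg^{-1}=\mathcal O_{gHg^{-1}},\qquad \mathcal O_{H'}\subset\mathcal O_H\ \text{ if }H\le H',\qquad \dim L_H=(q/|H|)^{\dim V^H}.$$

**Lemma 4.2.**

*(a) The map $\mathcal O_H\to\operatorname{End}_k(L_H)$ is surjective.*

*(b) If $H\le H'$, every composition factor of $L_H$ over $\mathcal O_{H'}$ is isomorphic to $L_{H'}$.*

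*Proof.* (a) The operator $\partial^{[|H|\alpha]}$ acts as the Hasse derivative $\partial_z^{[\alpha]}$. Consider the $(\dim L_H)^2$ operators $z^\beta\partial_z^{[\alpha]}$ with $0\le\alpha_i,\beta_i<q/|H|$. They are linearly independent: apply a supposed relation to $z^\alpha$, where $\alpha$ is minimal among the indices that occur.

(b) Let $X$ be a composition factor. Elements of $J_{H'}$ vanish at the origin, so $J_{H'}$ acts nilpotently on $L_H$. By the Leibniz rule, $J_{H'}X$ is a submodule of $X$. Hence $J_{H'}X=0$.

Let $u\in V^{H'}$ and $0<j<|H'|$. Then $\partial_u^{[j]}(A_{H'})\subset J_{H'}$, because $\partial_u^{[j]}$ kills $|H'|$-th powers. By the Leibniz rule, $\partial_u^{[j]}$ acts on $X$ as an $\mathcal O_{H'}$-linear endomorphism. It is nilpotent, so it acts as zero. It also acts as zero on $L_{H'}$.

For $0\le j<|H'|$ we have $\partial_u^{[a|H'|+j]}=\partial_u^{[a|H'|]}\partial_u^{[j]}$. So the image of $\mathcal O_{H'}$ in $\operatorname{End}_k(X\oplus L_{H'})$ is spanned by products of elements of $A_{H'}/J_{H'}$ with operators $\partial^{[|H'|\alpha]}$. Its dimension is at most $(\dim L_{H'})^2$. By (a), this image is isomorphic to $\operatorname{End}_k(L_{H'})$, whose only simple module is $L_{H'}$. ∎

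### 4.2. A cohomological estimate

We use standard properties of Tate cohomology $\hat H^*$; see [Br]. Let $E\ne1$ be a $p$-group. Each maximal subgroup $K$ is normal of index $p$. Let $\beta_K\in H^2(E,k)$ be the class of the exact sequence
$$0\to k\to k[E/K]\xrightarrow{\ \sigma-1\ }k[E/K]\to k\to0,\tag{1}$$
where $\sigma$ generates $E/K$. Put $\zeta=\prod_K\beta_K$. This is the product of Bocksteins familiar from work of Serre and Chouinard.

Sequence (1) splits over $K$, so $\zeta$ restricts to zero on every proper subgroup of $E$. Let $M$ be a $kE$-module, let $E'\subsetneq E$, and let $a\in\operatorname{End}_{kE'}(M)$. The endomorphism $\operatorname{Tr}_{E'}^E(a)$ acts on cohomology as $\mathrm{cor}\circ a_*\circ\mathrm{res}$. Therefore
$$\operatorname{Tr}_{E'}^E(a)\ \text{ annihilates }\ \zeta\hat H^*(E,M).\tag{2}$$

**Lemma 4.3.** *Let $E$ act linearly on a space $U$ of dimension $d$, and let $\mathfrak n$ be the homogeneous maximal ideal of $k[U]$. For each $i\ge0$,*
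$$\dim_k\ \zeta^{2^d}\hat H^i\big(E,k[U]/\mathfrak n^{[q]}\big)=O\big(q^{\dim U^E}\big).$$

*Proof.* Choose coordinates such that each $z_j$ is invariant modulo $z_1,\dots,z_{j-1}$. Put $M_j=k[U]/(z_1^q,\dots,z_j^q)$. A subscript $\le t$ denotes the part of polynomial degree at most $t$. We prove by induction on $j$ that
$$\dim\ \zeta^{2^j}\hat H^i(E,M_j)_{\le t}\le c_{i,j}(t+1)^{\dim U^E}$$
for all $i,t\ge0$, with $c_{i,j}$ independent of $q$ and $t$.

For $j=0$, the module $\zeta\hat H^i(E,k[U])$ is finitely generated and graded over $k[U]^E$. By (2), it is killed by all transfers from proper subgroups. By Lemma 3.1, its Krull dimension is at most $\dim U^E$. This gives the estimate.

For $j>0$, multiplication by $z_j^q$ gives an exact sequence of graded $kE$-modules
$$0\to M_{j-1}(-q)\to M_{j-1}\to M_j\to0.$$
Put $\eta=\zeta^{2^{j-1}}$, and let $h$ be its cohomological degree. The connecting map sends $\eta\hat H^i(E,M_j)$ into $\eta\hat H^{i+1}(E,M_{j-1}(-q))$. Its kernel lies in the image of $\hat H^{i+h}(E,M_{j-1})$. Multiplying once more by $\eta$ gives
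$$\dim\eta^2\hat H^i(E,M_j)_{\le t}\le\dim\eta\hat H^{i+1}(E,M_{j-1})_{\le t-q}+\dim\eta\hat H^{i+h}(E,M_{j-1})_{\le t}.$$
This completes the induction. Now take $j=d$ and $t=dq$. ∎

### 4.3. Proof of Theorem 4.1

Let $\mathcal F$ be the free associative $k$-algebra on the set of pairs $(Q,b)$ with $Q\le G$ and $b\in\mathcal O_Q$. For $H\le G$, define a homomorphism
$$\tau_H:\mathcal F\to\mathcal O_H,\qquad \tau_H(Q,b)=\sum_{gQ\in(G/Q)^H}gbg^{-1}.$$
Each summand lies in $\mathcal O_H$, because $H$ fixes $gQ$ exactly when $H\le gQg^{-1}$.

Regard $L_H$ as an $\mathcal F$-module through $\tau_H$, and write $\ell$ for length over $\mathcal F$. We prove that $\ell(L_H)$ is bounded, by descending induction on $|H|$. Since $\tau_1(\mathcal F)\subset\mathcal E_q$, the case $H=1$ gives the theorem.

Fix $H$, and assume the claim for all subgroups of larger order. Put $L=L_H$ and $W=N_G(H)/H$. The normalizer permutes $(G/Q)^H$, so the actions of $W$ and $\mathcal F$ on $L$ commute. Thus the groups $\hat H^i(E,L)$, for $E\le W$, are $\mathcal F$-modules. Cohomological maps that are natural in $L$ are $\mathcal F$-linear.

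**Step 1: reduction to Tate cohomology.** We have $L\cong\operatorname{Hom}_{kW}(kW,L)$, and $kW$ has a composition series with $|W|$ trivial factors. By left exactness, $\ell(L)\le|W|\,\ell(L^W)$.

Let $0\ne x\in L^W$ and $y\in L$. By Lemma 4.2(a), there is $b\in\mathcal O_H$ with $bx=y$. Then
$$\tau_H(H,b)x=\sum_{w\in W}wbw^{-1}x=\operatorname{Tr}_1^W(y).$$
So $\operatorname{Tr}_1^W(L)$ is zero or simple. Since $\hat H^0(W,L)=L^W/\operatorname{Tr}_1^W(L)$, we obtain
$$\ell(L)\le|W|\big(1+\ell(\hat H^0(W,L))\big).$$

It remains to show that $\ell(\hat H^i(E,L))$ is bounded for each $E\le W$ and each $i\ge0$. We use a second induction, on $|E|$. For $E=1$ these groups vanish; this also settles the initial case $H=G$. Let $E=H'/H\ne1$.

**Step 2: kernels of powers of $\zeta$.** Split (1) into two short exact sequences and tensor them with $L$. Up to sign, multiplication by $\beta_K$ on $\hat H^j(E,L)$ is the composite of the two connecting maps. By Shapiro's lemma, their kernels are quotients of $\hat H^j(K,L)$ and $\hat H^{j+1}(K,L)$. These have bounded length by the induction on $|E|$.

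Consequently, multiplication by any fixed power of $\zeta$ on $\hat H^i(E,L)$ has kernel of bounded length. It suffices to bound the length of
$$N=\zeta^{2^d}\hat H^i(E,L),\qquad d=\dim V^H.$$

**Step 3: the action on $N$.** Decompose $(G/Q)^H$ into $E$-orbits. The fixed points contribute $\tau_{H'}(Q,b)$ to $\tau_H(Q,b)$. Every other orbit contributes a transfer from a proper subgroup of $E$, and this kills $N$ by (2). Hence $\mathcal F$ acts on $N$ through $\tau_{H'}$.

The algebra $\mathcal O_{H'}$ commutes with $E$ on $L$. Computing cohomology with cochains exhibits $N$ as an $\mathcal O_{H'}$-subquotient of a finite sum of copies of $L$. By Lemma 4.2(b), $N$ has a composition series over $\mathcal O_{H'}$ with all factors isomorphic to $L_{H'}$. Thus
$$\ell(N)=\frac{\dim N}{\dim L_{H'}}\;\ell(L_{H'}).$$

**Step 4: counting dimensions.** As a $kE$-module, $L=k[U]/\mathfrak n^{[q/|H|]}$, where $U$ is a fixed Frobenius twist of $V^H$. In particular, $\dim U^E=\dim V^{H'}$. By Lemma 4.3,
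$$\dim N=O\big(q^{\dim V^{H'}}\big)=O(\dim L_{H'}).$$
Since $|H'|>|H|$, the length $\ell(L_{H'})$ is bounded. Therefore $\ell(N)$ is bounded. ∎

## 5. Finite length and FFRT for invariant rings

**Proof of Theorem A(2).** We may assume that $k$ is algebraically closed and $G$ is a $p$-group. Put $\tilde S=S[x_0]$, with $x_0$ fixed by $G$, and define $\tilde{\mathfrak m}$ and $\tilde{\mathcal E}_q$ accordingly. Let $C_0$ be the bound of Theorem 4.1 for $\tilde S$. Put $c=1+\deg f$.

Let $0=\mathcal N_0\subsetneq\dots\subsetneq\mathcal N_m$ be $D_R$-submodules of $R_f$. Choose $w_i\in\mathcal N_i\setminus\mathcal N_{i-1}$. For large $q$, each $h_i=f^qw_i$ lies in $R$ and has degree at most $cq$. Let $\tilde h_i\in\tilde S$ be its homogenization to degree $cq$.

The ideals $\mathfrak a_j=(\tilde{\mathfrak m}^j)^{[q]}$ are $\tilde{\mathcal E}_q$-submodules. Multiplication by the $q$-th powers of the monomials of degree $j$ gives an $\tilde{\mathcal E}_q$-linear isomorphism
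$$(\tilde S/\tilde{\mathfrak m}^{[q]})^{\oplus\binom{j+n}{n}}\cong\mathfrak a_j/\mathfrak a_{j+1}.$$
Every monomial of degree $cq$ lies in $\mathfrak a_{c'}$, where $c'=\max(c-n,0)$. The length of $\mathfrak a_{c'}/\mathfrak a_{c+1}$ is at most
$$C_0(n+1)\binom{c+n}{n}\le C_0(n+1)^2c^n.$$

It suffices to show that the submodules of $\mathfrak a_{c'}/\mathfrak a_{c+1}$ generated by $\tilde h_1,\dots,\tilde h_i$ increase strictly with $i$. Suppose they do not. The ring $\tilde{\mathcal E}_q$ is graded, and $\mathfrak a_{c+1}$ vanishes in degree $cq$. So for some $i$,
$$\tilde h_i=\sum_{j<i}\theta_j(\tilde h_j),\qquad \theta_j\in\tilde{\mathcal E}_q\text{ of degree }0.$$

Each $\theta_j$ acts on the degree-zero part of $\tilde S[x_0^{-1}]$, which we identify with $S$. This action is $S^{(q)}$-linear and $G$-equivariant, so it restricts to some $\delta_j\in D_R^{(e)}$. Dividing the relation by $x_0^{cq}$ and then by $f^q$ gives $w_i=\sum_{j<i}\delta_j(w_j)\in\mathcal N_{i-1}$. This is a contradiction. ∎

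**Proof of Theorem C.** First suppose that $k$ is finite and $G$ is a $p$-group. Regard $S$ as a graded module over the skew group ring $S^{(q)}*G$. Its endomorphism ring is $\mathcal E_q$, whose formation commutes with extension of scalars to $\bar k$. Let $C_0$ be the bound of Theorem 4.1 over $\bar k$.

Let $X=\varepsilon S$ be a graded indecomposable summand, where $\varepsilon\in\mathcal E_q$ is an idempotent of degree zero. Then $X$ is free over $S^{(q)}$. We claim that its rank is at most $C_0$.

Put $\bar X=\varepsilon(S/\mathfrak m^{[q]})$, and let $\Lambda$ be the image of $\varepsilon\mathcal E_q\varepsilon$ in $\operatorname{End}_k(\bar X)$. Multiplication by an idempotent takes a simple module to zero or to a simple module over the corner ring. Hence $\bar X\otimes\bar k$ has length at most $C_0$ over $\Lambda\otimes\bar k$.

The algebra $\Lambda$ is finite-dimensional and graded, and $\Lambda_0$ is local. Homogeneous elements of nonzero degree are nilpotent, so $\Lambda_i\Lambda_{-i}\subset\operatorname{rad}\Lambda_0$ for $i\neq0$. Thus
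$$\operatorname{rad}\Lambda_0\oplus\bigoplus_{i\ne0}\Lambda_i$$
is an ideal spanned by nilpotent elements. By a theorem of Wedderburn, it is nilpotent. The quotient is a finite division ring, hence a field. So all simple $\Lambda\otimes\bar k$-modules are one-dimensional, and $\operatorname{rank}X=\dim\bar X\le C_0$.

Since $X$ is indecomposable, its degrees lie in one residue class modulo $q$. Its generators have degrees between $0$ and $n(q-1)$. Identify $S$ with $S^{(q)}$ by the equivariant ring isomorphism $s\mapsto s^q$, and shift and rescale the grading. Then $X$ becomes a graded $S*G$-module that is $S$-free of rank at most $C_0$, with a basis in degrees from $\{0,\dots,n\}$.

Such a module is determined by these degrees and by the matrices through which $G$ acts on the basis. The entries are forms of degree at most $n$ over the finite field $k$. So there are finitely many possibilities, independently of $q$. Taking invariants shows that every $F^e_*(S^G)$ is a direct sum of shifts of finitely many modules $X^G$.

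For arbitrary $G$ over a finite field, $F^e_*(S^G)$ is a graded direct summand of $F^e_*(S^{G_p})$, and $S^{G_p}$ is finite over $S^G$. The graded Krull–Schmidt theorem gives FFRT.

Finally, under the hypothesis of the theorem, $G$ is defined over a finite subfield $k_0\subset k$. Let $R'$ be its invariant ring over $k_0$. Then $S^G=R'\otimes_{k_0}k$, and $F^e_*(S^G)\cong(F^e_*R')\otimes_{k_0}k$ because $k$ is perfect. ∎

## 6. Rings that locally have FFRT

We use the following published results.

* **(G1)** If $M$ is finitely generated and $\kappa:F_*M\to M$ is linear, then the chain $\kappa^e(M)$ stabilizes ([Ga, Lemma 13.1], [BB, Proposition 2.14]).
* **(G2)** Every F-finite ring is a quotient of an F-finite regular ring [Ga, Remark 13.6].
* **(BB)** Over an F-finite regular ring, an F-finite $F$-module in the sense of [Ly] has finite length as an $F$-module [BB, §5].
* **(L)** Over an F-finite regular local ring, such a module has finite length as a $D$-module [Ly, Theorem 5.7].
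* **(FD)** Over an F-finite regular ring, $F^*$ is an autoequivalence of the category of $D$-modules, and the structure map of an $F$-module is $D$-linear [ABL, §2].

**Lemma 6.1.** *An F-finite $F$-module $\mathcal M$ over any F-finite regular ring has finite length as a $D$-module.*

*Proof.* By (BB), we may assume that $\mathcal M$ is a simple $F$-module. Each $H^0_I(\mathcal M)$ is an $F$-submodule, so $\mathcal M$ has a unique associated prime $\mathfrak q$.

Every nonzero localization $\mathcal M_{\mathfrak p}$ is again a simple $F$-module. Its $D$-socle is nonzero by (L) and is an $F$-submodule by (FD). Hence $\mathcal M_{\mathfrak p}$ is a semisimple $D$-module.

Let $\mathcal N\ne0$ be a $D$-subquotient of $\mathcal M$, and choose $\mathfrak p$ with $\mathcal N_{\mathfrak p}\ne0$. Then $\mathcal N_{\mathfrak p}$ embeds in $\mathcal M_{\mathfrak p}$, so $\mathcal N_{\mathfrak q}\ne0$. The length of $\mathcal M$ is therefore at most that of $\mathcal M_{\mathfrak q}$, which is finite by (L). ∎

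**Proposition 6.2.** *Let $R$ be F-finite, let $M$ be a finitely generated module, and let $\kappa_1,\dots,\kappa_r:F_*M\to M$ be linear. For a submodule $Y\subset M$, put $T(Y)=\sum_j\kappa_j(Y)$.*

*(a) The chain $T^e(M)$ stabilizes.*

*(b) There is a uniform upper bound on the length $m$ of chains $Y_0\subset\dots\subset Y_m$ such that $T^e(Y_{i-1})\ne T^e(Y_i)$ for all $i$ and all $e\ge0$.*

*Proof.* We reduce to a single operator by adjoining variables $t_1,\dots,t_r$. For $x\in M$ and $0\le\beta_i<p$, define
$$\kappa(x\,t^{p\alpha+\beta})=\begin{cases}\kappa_j(x)\,t^\alpha&\text{if }t^\beta=t_j,\\0&\text{if }t^\beta\notin\{t_1,\dots,t_r\}.\end{cases}$$
This gives an $R[t]$-linear map $F_*(M[t])\to M[t]$ with $\kappa(Y[t])=T(Y)[t]$. So we may assume that $r=1$ and $T=\kappa$. Then (a) is (G1).

For (b), we may assume by (G2) that $R$ is regular. An equality $\kappa^e(Y)=\kappa^e(Y')$ persists as $e$ grows. So bounds on the members of a finite affine open cover add up to a global bound. We may therefore assume that the invertible $F_*R$-module $\operatorname{Hom}_R(F_*R,R)$ is free.

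Now $F^*$ is exact and right adjoint to $F_*$. Let $\gamma_e:M\to F^{e*}M$ be adjoint to $\kappa^e$. For submodules $Y,Z\subset M$,
$$\kappa^e(Y)\subset Z\iff\gamma_e(Y)\subset F^{e*}Z.$$
Let $\mathcal M=\varinjlim F^{e*}M$ be the F-finite $F$-module generated by $\gamma_1$.

Suppose that the images of $Y_{i-1}$ and $Y_i$ generate the same $D$-submodule of $\mathcal M$. Since $Y_i$ is finitely generated, for large $e$ we have
$$\gamma_e(Y_i)\subset D_R^{(e)}\gamma_e(Y_{i-1})\subset F^{e*}\big(\kappa^e(Y_{i-1})\big).$$
Then $\kappa^e(Y_i)=\kappa^e(Y_{i-1})$, contrary to hypothesis. So $m$ is at most the $D$-length of $\mathcal M$, which is finite by Lemma 6.1. ∎

**Proof of Theorem B.** Write $\operatorname{add}M$ for the class of direct summands of finite sums of copies of $M$. A module $N$ lies in $\operatorname{add}M$ exactly when $\mathrm{id}_N=\sum_a\iota_a\pi_a$ for some maps $\pi_a:N\to M$ and $\iota_a:M\to N$. Equivalently, the composition map
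$$\operatorname{Hom}(M,N)\otimes\operatorname{Hom}(N,M)\to\operatorname{End}(N)$$
is surjective. For finitely generated modules, this is an open condition that can be checked after completion.

We globalize as in [QG, §3]. The loci on which $F_*^{m+1}R\in\operatorname{add}\bigoplus_{e\le m}F^e_*R$ are open and increase with $m$. By the hypothesis and the Krull–Schmidt theorem, they cover $\operatorname{Spec}R$. So one of them is all of $\operatorname{Spec}R$. For that $m$, put $M=\bigoplus_{e\le m}F^e_*R$. Then $F^e_*R\in\operatorname{add}M$ for every $e$.

Following [TT], for $X\subset R$ let $I_e(X)\subset M$ be the submodule generated by all $\phi(x)$, with $x\in X$ and $\phi\in\operatorname{Hom}_R(F^e_*R,M)$. Writing $\mathrm{id}_{F^e_*R}=\sum\iota_a\pi_a$ shows that
$$y\in D_R^{(e)}X\iff I_e(y)\subset I_e(X).\tag{3}$$

Let $\psi_1,\dots,\psi_r$ generate the $R$-module $\operatorname{Hom}_R(F_*M,M)$. Every $\phi:F^{e+1}_*R\to M$ equals $\sum_a(\phi\circ F_*\iota_a)\circ F_*\pi_a$. Therefore $I_{e+1}(X)=\sum_j\psi_j(I_e(X))$. Put $\kappa_j(x)=\psi_j(f^{p-1}x)$, and define $T$ as in Proposition 6.2. Then
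$$I_{e+1}(f^{pq-q}X)=T(I_e(X)).\tag{4}$$

*Generation.* Since $I_0(1)=M$, formula (4) gives $I_e(f^{q-1})=T^e(M)$. This chain stabilizes by Proposition 6.2(a), which is the statement asked for in [TT]. We now finish as in [AL, TT]. For large $e$,
$$I_{e+1}(f^{pq-p})\subset I_e(f^{q-1})=I_{e+1}(f^{pq-1}).$$
The inclusion comes from precomposition with the Frobenius map $F^e_*R\to F^{e+1}_*R$.

By (3), some $\delta\in D_R^{(e+1)}$ sends $f^{pq-1}$ to $f^{pq-p}$. Thus $\delta(1/f)=1/f^p$. Applying this to $f^p,f^{p^2},\dots$ proves that $R_f=D_R\cdot f^{-1}$.

*Finite length.* Let $0=\mathcal N_0\subsetneq\dots\subsetneq\mathcal N_m$ be $D_R$-submodules of $R_f$. Choose $w_i=g_i/f^{q_0}\in\mathcal N_i\setminus\mathcal N_{i-1}$, with a common $q_0=p^{e_0}$. Put $Y_i=I_{e_0}(g_1,\dots,g_i)$. By (4), for $e\ge e_0$,
$$T^{e-e_0}(Y_i)=I_e(f^{q-q_0}g_1,\dots,f^{q-q_0}g_i).$$
If this module equalled $T^{e-e_0}(Y_{i-1})$, then (3) and division by $f^q$ would give $w_i\in\mathcal N_{i-1}$. So Proposition 6.2(b) bounds $m$. ∎

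## 7. Counterexamples

Let $k$ be algebraically closed, and put $P=k[x,y,z]$. Let $g\in P$ be a cubic form defining a smooth curve $Z\subset\mathbb P^2$. The cone over an elliptic curve is known to have few differential operators; see for instance [JNQ]. We use the following form of this fact.

**Lemma 7.1.** *Let $a,b\ge1$ and $N>a+3(b-1)$. No $P^{(q)}$-linear map $\theta:P/(g^b)\to P/(g)$ satisfies $\theta(x^{-a})=x^{-N}$ after inverting $x$.*

*Proof.* Suppose $\theta$ exists. We may replace it by its homogeneous component of degree $a-N$. It then defines a nonzero map of sheaves on $\mathbb P^2$,
$$F^e_*\mathcal O_{bZ}(-a)\to F^e_*\mathcal O_Z(-N).$$
The source is filtered by the sheaves $F^e_*\mathcal O_Z(-a-3i)$ with $0\le i<b$.

For a line bundle $\mathcal L$ on $Z$, the bundle $F^{e*}F^e_*\mathcal L$ is filtered by $q$ line bundles $\mathcal L\otimes\Omega_Z^{\otimes j}\cong\mathcal L$. So $F^e_*\mathcal L$ is semistable of slope $(\deg\mathcal L)/q$. Since $-a-3i>-N$, every factor of the source has larger slope than the target. The map is therefore zero, a contradiction. ∎

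**Proof of Theorem D.** If $R_f$ is finitely generated over $D_R$, then it is generated by $f^{-a}$ for some $a\ge1$. We rule this out in both examples.

(1) Let $R=P[u,v]/(uv-g)$ and $f=ux$. This ring is positively graded, with $x,y,z$ of degree $2$ and $u,v$ of degree $3$. The ring $R_u=P[u^{\pm1}]$ is regular. For $q>3$, the term $\pm u^{q-1}v^{q-2}g$ shows that
$$u(uv-g)^{q-1}\notin(x,y,z,u,v)^{[q]}.$$
By Glassbrenner's criterion [Gl], these facts imply that $R$ is strongly F-regular.

Now grade $R\subset P[u^{\pm1}]$ by the exponent of $u$. For $j>0$, its part of degree $-j$ is $g^jPu^{-j}$. Suppose that $\delta\in D_R^{(e)}$ sends $f^{-a}$ to $u^{-1}x^{-4a}$. We may take $\delta$ homogeneous of degree $a-1$.

The formula $\theta(h)=u\,\delta(u^{-a}h)$ defines a $P^{(q)}$-linear map $P\to P$. Since $\delta(R)\subset R$, we have $\theta(g^aP)\subset gP$. Moreover $\theta(x^{-a})=x^{-4a}$. This contradicts Lemma 7.1 with $b=a$.

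(2) Let $S=P[w,s,t]$. Let $\sigma$ be the automorphism of order $p$ that fixes $P[w]$ and satisfies
$$\sigma(s)=s+g,\qquad\sigma(t)=t+w.$$
Put $R=S^{\langle\sigma\rangle}$ and $f=x$.

The action is free outside $V(g,w)$. On this open set the quotient map is étale, so $S$ agrees there with $R\otimes_{R^{(q)}}S^{(q)}$. Thus any $\delta\in D_R^{(e)}$ has an equivariant extension $\delta\otimes1$ on this open set. Since $V(g,w)$ has codimension two, the extension preserves $S$. It follows that $\delta$ preserves the ideal $I=\operatorname{Tr}(S)$ of $R$.

We have $g^{p-1}=-\operatorname{Tr}(s^{p-1})\in I$. Also $I\subset(g,w)S$, because $\sigma$ acts trivially modulo $(g,w)$. So $\delta$ induces a $P^{(q)}$-linear map
$$P/(g^{p-1})\to R/I\xrightarrow{\ \delta\ }R/I\to S/(g,w,s,t)=P/(g).$$
By Lemma 7.1, $\delta(x^{-a})\ne x^{-a-3p}$. Hence $x^{-a}$ does not generate $R_x$. ∎
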